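\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\g}{\mathfrak g}
\newcommand{\rr}{\mathfrak r}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\s}{\mathbf s}
\newcommand{\hS}{\widehat S}

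\title{Grothendieck rings of shifted quantum affine superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a basic Lie superalgebra other than $\mathfrak{psl}_{n|n}$, with an arbitrary Dynkin diagram. We determine the Grothendieck ring of finite-dimensional modules over its shifted quantum affine superalgebras, including the unshifted one. The $q$-character map identifies it with the ring of Laurent polynomials that satisfy the screening conditions at the simple roots. This extends the Frenkel--Mukhin theorem to the super case and gives a quantum affine counterpart of the Sergeev--Veselov theorem.

The main step shows that extremal weights never cancel in a virtual $q$-character, even when it is expanded a priori into infinitely many, possibly infinite-dimensional, simple modules. The proof is uniform in type and realizes the reflections of the root system, even and odd, by quiver mutations. It also identifies the Grothendieck ring with an upper cluster algebra whose cluster monomials are simple classes.
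\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

The $q$-character of a module over a quantum affine algebra records the spectrum of the Cartan--Drinfeld currents. Frenkel and Reshetikhin \cite{FR} conjectured, and Frenkel and Mukhin \cite{FM} proved, that the ring of finite-dimensional $q$-characters is the intersection of the kernels of the screening operators. The Grothendieck ring is therefore cut out by rank-one conditions, one for each simple root. For the shifted quantum affine algebras of Finkelberg and Tsymbaliuk \cite{FT}, the corresponding ring is a cluster algebra \cite{HL2,Her}. Simplicity of cluster monomials in this setting rests on \cite{Qin1,KKOP}, and category $\mathcal O$ is studied in \cite{GHL}.

Shifted quantum affine superalgebras were introduced by Negu\c t and Tsymbaliuk \cite{NT} and by Hu, Li and Luo \cite{HLL}. The latter paper establishes triangular decompositions, RTT realizations and coproducts in type A; see also \cite{RTT}. For type A, highest weight theory and $q$-characters were developed by Zhang \cite{Zh1,Zh2}, and shifted super Yangians are treated by Lu and Peng \cite{LP}. In other types, Feigin, Jimbo and Mukhin \cite{FJM} construct solutions of the screening conditions combinatorially, and Dahiya and Mukhin \cite{DM} study individual modules of exceptional type. To our knowledge it has remained open whether every finite solution comes from finite-dimensional modules. For Lie superalgebras themselves, the Grothendieck ring was described by Sergeev and Veselov \cite{SV}.

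The argument of \cite{FM} subtracts simple characters one at a time, and both of its ingredients fail in the super case. First, the process has no evident reason to stop, because infinitely many highest weights of finite-dimensional modules can lie below a given one. Second, outside types A and C, finite-dimensionality involves an even root which is not simple, so it is invisible in rank one. In fact the analogous statement for $\g$ is false. If $\g=D(2,1;\alpha)$ has three odd simple roots, then $\prod_i(1-e^{-\alpha_i})$ satisfies the three rank-one conditions on supercharacters but is not Weyl group invariant. We show that for quantum affine superalgebras the rank-one conditions are nevertheless sufficient.

\subsection{Main results}

Let $\g$ be one of $\mathfrak{sl}_{m|n}$ ($m\ne n$), $\mathfrak{osp}_{m|2n}$, $D(2,1;\alpha)$, $F(4)$, $G(3)$, or a simple Lie algebra. Fix any base $(\alpha_i)_{i\in I}$ of its root system, and let $q$ be generic as in Section~\ref{sec:algebra}. Write $\U^\mu$, $\mu\in\Z^I$, for the shifted quantum affine superalgebras in their current presentation.

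Let $\rr$ be the group of $I$-tuples of rational functions which are regular and nonzero at infinity. Each $\Psi\in\rr$ is the highest $\ell$-weight of a simple module $L(\Psi)$. For $k=(i,a)\in I\times\C^\times$, let $g_k(\Psi)$ be the order of $\Psi_i$ at $a$, and let $y_k=A_{i,a}^{-1}\in\rr$ be the inverse simple $\ell$-root. Put $[x]_+=\max(x,0)$. An element of $\Z[\rr]$ satisfies the \emph{screening condition} at $k$ if its part supported on any coset $\Psi y_k^{\Z}$ is divisible by $(1+y_k)^{[-g_k(\Psi)]_+}$. Let $\W\subset\Z[\rr]$ be the ring defined by all these conditions.

\medskip\noindent
\textbf{Theorem A (the Grothendieck ring).}
The $q$-character map is an isomorphism
\[
\chi_q:\bigoplus_{\mu\in\Z^I}K_0(\U^\mu\text{-mod})\xrightarrow{\ \sim\ }\W ,
\]
where $\U^\mu$-mod is the category of finite-dimensional modules. See Theorem~\ref{thm:main}, and Corollary~\ref{cor:unshifted} for the unshifted algebra.

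\medskip\noindent
\textbf{Theorem B (extremal weights do not cancel).}
Expand $u\in\W$ as a possibly infinite combination of the series $\chi_q(L(\Psi))$. Then the weights of every module which occurs lie in the convex hull of the weights of $u$. In particular, $L(\Psi)$ is finite-dimensional if and only if $\Psi$ is a highest term of an element of $\W$. See Theorem~\ref{thm:hull}.

\medskip\noindent
\textbf{Theorem C (cluster structure).}
Let $\Gamma$ be the quiver on $I\times\C^\times$ with exchange matrix $b_{kl}=g_k(y_l)$. Then $\W$ is the upper cluster algebra of $\Gamma$ over the group ring of constant $\ell$-weights. Every cluster monomial is the $q$-character of a finite-dimensional simple module. See Theorem~\ref{thm:cluster}.

\subsection{Proof strategy and organization}

The proof has three steps. We first express each $\ell$-weight multiplicity of $L(\Psi)$ as the rank of a residue form that depends only on $\Gamma$. We then show that the resulting series transform under quiver mutation as cluster monomials do. Finally, we realize each simple reflection of the root system by mutations of $\Gamma$. A chain of reflections from the positive system to its opposite turns lowest weights into highest weights, and highest weights cannot cancel.

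Several ideas come from earlier work. The rank formula follows the shuffle approach to $q$-characters of Negu\c t \cite{N2}, and we use his duality theorem \cite{N1}. The shuffle bimodules of Section~\ref{sec:mutation}, their grading, and the expectation that they are free and compatible with mutation are due to Gaiotto, Grygoryev and Li \cite{GGL}; we prove the statement about characters that we need. Lemma~\ref{lem:expansion}, and the use of a green-to-red path to bound an expansion, follow Qin \cite{Qin2} and Gross, Hacking, Keel and Kontsevich \cite{GHKK}. The mutation sequence for an even root is that of Hernandez and Leclerc \cite{HL1}, and it induces Chari's braid operator \cite{Ch}. Odd reflections of deformed Cartan matrices appear in \cite{FJM}.

Section~\ref{sec:algebra} fixes the algebras and the screening conditions. Sections~\ref{sec:shuffle}, \ref{sec:mutation} and~\ref{sec:reflections} carry out the three steps, and Section~\ref{sec:ring} proves Theorems A--C. The appendices contain the residue calculation and two lemmas on shuffle algebras.

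\section{Shifted quantum affine superalgebras and screening conditions}\label{sec:algebra}

\subsection{Root data}
Let $\Delta$ be the root system of $\g$, with a nondegenerate invariant form. For a base $\Pi=(\alpha_i)_{i\in I}$, put $A_{ij}=(\alpha_i,\alpha_j)$ and let $|i|$ be the parity of $\alpha_i$. Our list of algebras ensures $\det A\ne0$. A root is even, isotropic, or \emph{black}, meaning odd and non-isotropic. We use the following standard facts \cite{Kac,Ser}.
\begin{itemize}
\item[(R1)] For distinct simple roots, $\alpha-\beta\notin\Delta$, and $\alpha+\beta\in\Delta$ if and only if $(\alpha,\beta)\neq0$.
\item[(R2)] If $\alpha$ is non-isotropic, then $n_{\alpha\beta}=-2(\alpha,\beta)/(\alpha,\alpha)$ is an integer for every root $\beta$. It is even if $\alpha$ is black, and nonnegative if $\alpha,\beta$ are distinct simple roots.
\item[(R3)] If $\alpha$ is isotropic and $(\alpha,\beta)\ne0$, then exactly one of $\beta\pm\alpha$ is a root.
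\item[(R4)] For $\alpha\in\Pi$, changing the sign of $\alpha$ (and of $2\alpha$, if it is a root) in the positive system gives the positive system of a base $r_\alpha\Pi$. If $\alpha$ is non-isotropic, $r_\alpha$ is the usual reflection. If $\alpha$ is isotropic, $r_\alpha$ sends $\alpha$ to $-\alpha$, sends $\beta$ to $\beta+\alpha$ when $(\alpha,\beta)\neq0$, and fixes the other simple roots.
\end{itemize}

Fix $\hbar\in\C$ and write $q^x=e^{\hbar x}$. We assume that $q^x\neq1$ for all nonzero $x$ in the additive group $\mathbb A$ generated by the $A_{ij}$. When the $A_{ij}$ are rational, this says that $q$ is not a root of unity. Put
\[
\gamma_x(z,w)=\frac{q^{-x}z-w}{z-q^{-x}w},\qquad
\gamma_{ij}=\begin{cases}\gamma_{2A_{ii}}/\gamma_{A_{ii}}&\text{if $i=j$ and $\alpha_i$ is black,}\\ \gamma_{A_{ij}}&\text{otherwise.}\end{cases}
\]
The first case is the structure function of quantum affine $\mathfrak{osp}_{1|2}$. In all cases
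\begin{equation}\label{eq:gamma}
\gamma_{ij}(z,w)\gamma_{ji}(w,z)=1,\qquad \gamma_{ii}(z,z)=-(-1)^{|i|}.
\end{equation}

\subsection{The current presentation}
Two-sided shifts reduce to one-sided shifts by reindexing the currents \cite[Section~3]{HLL}, so we use the latter.

\begin{definition}
For $\mu=(l_i)\in\Z^I$, let $\widetilde\U^\mu$ be generated by the coefficients of
\[
x_i^\pm(z)=\sum_{r\in\Z}x^\pm_{i,r}z^{-r},\qquad
\phi_i^+(z)=\sum_{r\ge0}\phi^+_{i,r}z^{-r},\qquad
\phi_i^-(z)=\sum_{r\ge-l_i}\phi^-_{i,-r}z^{r},
\]
and by the inverses of $\phi^+_{i,0}$ and $\phi^-_{i,l_i}$. The $x_{i,r}^\pm$ have parity $|i|$. The $\phi$'s are even and commute with each other, and
\begin{gather}
\phi_i^\epsilon(z)x_j^\mp(w)=\gamma_{ij}(z,w)^{\pm1}x_j^\mp(w)\phi_i^\epsilon(z),\label{eq:cartan}\\
[x_i^+(z),x_j^-(w)]=\delta_{ij}\kappa_i\,\delta(z/w)\bigl(\phi_i^+(z)-\phi_i^-(z)\bigr).\label{eq:mixed}
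\end{gather}
Here $\kappa_i\in\C^\times$ are fixed constants, and $\gamma_{ij}^{\pm1}$ is expanded in powers of $z^{-\epsilon}$.

A \emph{shifted quantum affine superalgebra} $\U^\mu$ is a quotient of $\widetilde\U^\mu$ by relations among the $x^+_{i,r}$ and among the $x^-_{i,r}$, homogeneous for the root lattice, which has a triangular decomposition with the same Cartan factor.
\end{definition}

This covers the type A algebras of \cite{HLL}, by the triangular decomposition proved there, and the shifted Drinfeld doubles of \cite{NT} with the above structure functions. The simple highest weight modules of $\U^\mu$ are those of $\widetilde\U^\mu$, so the form of the Serre relations plays no role.

For $\Psi\in\rr$, put $l_i=\sum_{a\in\C^\times}g_{(i,a)}(\Psi)$. Let $L(\Psi)$ be the simple $\U^\mu$-module generated by a vector $\omega$ which is killed by all $x^+_{i,r}$, and on which $\phi_i^\pm(z)$ acts by the expansion of $\Psi_i(z)$ in $z^{\mp1}$.

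Every finite-dimensional simple module is of this form. Indeed, the characters by which the $\phi^+_{i,0}$ act on the currents $x_j^+$ are multiplicatively independent, since $\det A\ne0$. Hence there is a common eigenvector $\omega$ of the $\phi$'s killed by all $x^+_{i,r}$. A linear relation among the $x^-_{i,r}\omega$, together with \eqref{eq:mixed}, gives a nonzero Laurent polynomial annihilating the difference of the eigenvalues of $\phi_i^+(z)$ and $\phi_i^-(z)$. So these eigenvalues are expansions of one rational function.

The $q$-character of a module $V$ is $\chi_q(V)=\sum_\Phi\dim V_\Phi\cdot\Phi$, where $V_\Phi$ is the generalized eigenspace of the $\phi$'s with eigenvalue $\Phi$.

\subsection{The quiver and the screening conditions}
Put $y_{(j,a)}=(\gamma_{ij}(z,a))_{i\in I}\in\rr$ and $b_{kl}=g_k(y_l)$. In the group ring $\Z[\C^\times]$, write $\{x\}=(q^x)-(q^{-x})$. Then $b_{(i,a),(j,a')}$ is the coefficient of $(a/a')$ in
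\begin{equation}\label{eq:c}
c_{ij}=\begin{cases}\{2A_{ii}\}-\{A_{ii}\}&\text{if $i=j$ and $\alpha_i$ is black,}\\ \{A_{ij}\}&\text{otherwise.}\end{cases}
\end{equation}
Throughout, a quiver means a skew-symmetric integer matrix. Thus $(b_{kl})$ is a locally finite quiver $\Gamma=\Gamma(\Pi)$ on $I\times\C^\times$.

\begin{lemma}\label{lem:rank}
The columns of $(b_{kl})$ are linearly independent. In particular, the $y_k$ are multiplicatively independent.
\end{lemma}
\begin{proof}
The determinant of $(c_{ij})$ lies in the group ring of $q^{\mathbb A}\simeq\mathbb A$. This ring is a domain, and $\Z[\C^\times]$ is free over it. Substituting $e^{\varepsilon x}$ for $(q^x)$ turns the determinant into $(2\varepsilon)^{|I|}\det A+O(\varepsilon^{|I|+1})$, which is nonzero.
\end{proof}

A \emph{$k$-string} of $u\in\Z[\rr]$ is the part of $u$ supported on a coset of $y_k^\Z$. Since $b_{kk}=0$, the function $g_k$ is constant on this coset. The ring $\W$ consists of those $u$ whose $k$-strings are divisible by $(1+y_k)^{[-g_k]_+}$ for every $k$.

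\begin{example}
Take $\g=\mathfrak{sl}_{2|1}$ with two isotropic simple roots and $A_{12}=1$, and let $\Psi=\bigl(\frac{z-q^{-2}a}{z-a},1\bigr)$. Then $\Psi(1+y_{(1,a)}+y_{(1,a)}y_{(2,q^{-1}a)})$ lies in $\W$. The first two terms form a string at $(1,a)$, the last two form a string at $(2,q^{-1}a)$, and there are no other poles.
\end{example}

\section{Shuffle algebras and a formula for \texorpdfstring{$q$}{q}-characters}\label{sec:shuffle}

In this section we attach a family of power series to a quiver $Q=(b_{jk})_{j,k\in J}$. For $Q=\Gamma$ these are the normalized $q$-characters of the simple modules.

For a finitely supported $v\in\N^J$, take $v_j$ numbered \emph{letters} of each color $j$, with a variable $z_s$ for each letter $s$. Put $|v|=\sum_jv_j$. Let $\Alt=\sum_w\sgn(w)w$, summed over the color-preserving permutations of the letters. For letters $s,s'$ of colors $j,k$, and for a total order $\sigma$ on the letters, put
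\[
\zeta(s,s')=(z_s-z_{s'})^{[b_{kj}]_+},\qquad Z_\sigma=\prod_{s<_\sigma s'}\zeta(s,s').
\]
Let $S_v$ (resp.\ $\hS_v$) be the span of the elements $\Alt(fZ_\sigma)$, where $f$ is a polynomial (resp.\ a Laurent polynomial). Concatenation of orders defines the shuffle product
\[
\Alt(fZ_\sigma)*\Alt(f'Z_{\sigma'})=\Alt(ff'Z_{\sigma\sigma'}),
\]
where the letters of the second factor are numbered after those of the first. We obtain algebras $S=\bigoplus_vS_v\subset\hS=\bigoplus_v\hS_v$, and we write $S_+=\bigoplus_{v\ne0}S_v$. Each $S_v$ is a module over the color-symmetric polynomials.

Let $\bar\sigma$ be the order opposite to $\sigma$. Let $\Res_\sigma$ be the coefficient of $\prod_sz_s^{-1}$ in the expansion in the region where $|z_s|\ll|z_{s'}|$ for $s<_\sigma s'$. Define a form on $\hS_v$ by
\begin{equation}\label{eq:form}
\bigl(G,\Alt(hZ_\tau)\bigr)=\Res_\tau\frac{hG}{Z_{\bar\tau}}.
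\end{equation}
For $G=\Alt(fZ_\sigma)$, the right-hand side equals
\begin{equation}\label{eq:gram}
\sum_w\sgn(w)\Res_\tau\Bigl(w(f)\,h\prod_{s<s'\text{ in both $w\sigma$ and $\tau$}}\frac{\zeta(s,s')}{\zeta(s',s)}\Bigr).
\end{equation}
In each summand $\Res_\tau$ may be replaced by $\Res_{w\sigma}$, because the two orders agree on every pair that contributes a pole. Hence the form is well defined and symmetric.

\begin{definition}
For $g\in\Z^J$, let $z^g$ be the product of $z_s^{g_j}$ over all letters $s$, where $j$ is the color of $s$. Let $r_g(v)$ be the rank of the form $(G,G')\mapsto(z^gG,G')$ on $S_v$, and put
\[
F^Q_g=\sum_vr_g(v)y^v .
\]
\end{definition}

The rank is finite by homogeneity, and $F^Q_g$ has constant term $1$. The number $r_g(v)$ depends only on the restrictions of $Q$ and $g$ to the support of $v$. So $F_g^Q$ restricts to a full subquiver by setting the other variables $y_j$ to zero.

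\begin{theorem}\label{thm:qchar}
For every $\Psi\in\rr$ we have $\chi_q(L(\Psi))=\Psi\cdot F^\Gamma_{g(\Psi)}$. This series has finitely many terms of each total degree in the $y_k$.
\end{theorem}
\begin{proof}
The contravariant form of $L(\Psi)$ is a sum of iterated residues. Near each point it agrees with \eqref{eq:gram} up to units. The details are in Appendix~\ref{app:residue}.
\end{proof}

\section{Mutation of simple characters}\label{sec:mutation}

In this section $Q$ is finite. We compare the series $F^Q_g$ with those of a mutated quiver.

\subsection{Seeds and graded characters}
We use principal coefficients. Let $M$ be the lattice with basis $f_j,b_j$ ($j\in J$) and the skew form
\[
\langle f_j,f_k\rangle=0,\qquad\langle f_j,b_k\rangle=\delta_{jk},\qquad\langle b_j,b_k\rangle=b_{kj}.
\]
A \emph{seed} is a family $\s=(b_j)$ obtained from this one by the operations
\begin{equation}\label{eq:mutation}
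\s\mapsto\s':\qquad b'_k=-b_k,\qquad b'_j=b_j+[\langle b_j,b_k\rangle]_+b_k\quad(j\ne k)
\end{equation}
and their inverses. The quiver of a seed is read off from the form, and \eqref{eq:mutation} induces quiver mutation at $k$. Given a seed and $m\in M$, put $m_j=\langle m,b_j\rangle$. The change of cluster variables from $\s$ to $\s'$ is $X^m\mapsto X^m(1+Y)^{m_k}$, where $Y=X^{b_k}$.

A \emph{cone} for $\s$ is a set $m+\sum_j\N b_j$. For $g\in M$, put
\[
\chi_\s(g)=X^g\,F^Q_{(g_j)}\big|_{y_j=X^{b_j}},
\]
where $Q$ is the quiver of $\s$. Strings and screening conditions are defined as before, with $X^{b_k}$ and $m_k$ in place of $y_k$ and $g_k$. We write $u_c$ for the string of $u$ on a coset $c$ of $\Z b_k$.

For the proof we work in the quantum torus $X^mX^{m'}=t^{\langle m,m'\rangle}X^{m+m'}$ over $\Z((t))$, completed along cones. Give a letter $s$ of color $j$ the vector $\beta_s=b_j$. To a homogeneous element of $\hS_v$ of degree $D$ assign the monomial
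\begin{equation}\label{eq:degree}
t^{n}X^{\sum_s\beta_s},\qquad n=2D+|v|-\sum_{\{s,s'\}}|\langle\beta_s,\beta_{s'}\rangle|.
\end{equation}
Since $2[x]_+-|x|=x$, this assignment is multiplicative for the shuffle product. Let $\ch$ be the resulting character of a graded subquotient of $\hS$. Following \cite{GGL}, consider
\[
B(g)=S*z^gS\subset\hS,\qquad H_g=\ch(B(g))\,X^g .
\]

\begin{proposition}\label{prop:ratio}
The series $H_0^{-1}H_g$ has coefficients in $\Z[t^{\pm1}]$ and specializes to $\chi_\s(g)$ at $t=1$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:free}, $B(g)$ is a free left $S$-module, so $H_g=H_0\ch(B(g)/S_+*B(g))X^g$. The same lemma gives $S_+*B(g)=B(g)\cap(S_+*\hS)$, and $S_+*\hS=S^\perp$ by Lemma~\ref{lem:perp}. Since $B(g)=z^gS+S_+*B(g)$, we obtain
\[
B(g)/S_+*B(g)\simeq z^gS/(z^gS\cap S^\perp).
\]
The part of this space of content $v$ has dimension $r_g(v)$.
\end{proof}

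\subsection{The mutation formula}
The next theorem reduces to a duality between two lattices in a truncated polynomial ring.

\begin{theorem}\label{thm:mutation}
Let $\s'$ be the mutation of $\s$ at $k$, let $g\in M$, and put $g'=g+[g_k]_+b_k$. For every coset $c=m+\Z b_k$, the strings $\chi_\s(g)_c$ and $\chi_{\s'}(g')_c$ are Laurent polynomials, and
\[
\chi_{\s'}(g')_c=\chi_\s(g)_c\,(1+Y)^{m_k}.
\]
For $c=g+\Z b_k$ we have $\chi_\s(g)_c=X^g(1+Y)^{[-g_k]_+}$.
\end{theorem}
\begin{proof}
\emph{Step 1: an extra letter.}
Multiply $B(g)$ by $z^{[-g]_+}$. Introduce a letter $\ast$ with $\beta_\ast=g$ and $z_\ast=0$, and put $\zeta(s,s')=(z_s-z_{s'})^{[\langle\beta_s,\beta_{s'}\rangle]_+}$ for all letters. Then $B(g)$ becomes the span of the $\Alt(fZ_\sigma)$, where $f$ is a polynomial and $\sigma$ orders all letters, including $\ast$. The contribution of such an element to $H_g$ is given by \eqref{eq:degree}, with $\ast$ included in both sums but not counted in $|v|$.

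Fix the letters of colors other than $k$, including $\ast$. From now on $s$, $\sigma$, $Z_\sigma$ and $\Alt$ refer to these letters only. Let $R$ be the polynomial ring in their variables, and put
\[
n_s=\langle\beta_s,b_k\rangle,\quad\pi_s=(z-z_s)^{|n_s|},\quad P=\prod_{n_s>0}\pi_s,\quad N=\prod_{n_s<0}\pi_s.
\]
Call $s$ positive or negative according to the sign of $n_s$. Let $\rho$ and $\nu$ be the degrees of $P$ and $N$ in $z$. In the seed $\s'$ the letter $s$ has vector $\beta'_s=\beta_s+[n_s]_+b_k$, and $n_s$ changes sign.

Given $\sigma$, number the letters $1,\dots,l$ accordingly. A letter of color $k$ with variable $z$, placed just after the first $p$ letters, contributes the factor
\[
P_p=\prod_{s\le p,\ n_s>0}\pi_s\prod_{s>p,\ n_s<0}\pi_s\quad\text{for }\s,\qquad P'_p=PN/P_p\quad\text{for }\s',
\]
up to sign. Note that $P_l=P'_0=P$.

\emph{Step 2: removing an exterior algebra.}
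Polynomials which are alternating in the letters of color $k$ form the exterior algebra $\bigwedge_RR[z]$. Our part of $B(g)$ is $\Alt\sum_\sigma Z_\sigma\bigwedge\mathfrak b_\sigma$, where $\mathfrak b_\sigma\subset R[z]$ is the ideal generated by $P_0,\dots,P_l$, and $\bigwedge\mathfrak b_\sigma$ is the $R$-subalgebra it generates.

Identify $\mathcal A=R[z]/(P)$ with the polynomials of degree less than $\rho$. Then $\mathfrak b_\sigma=\mathfrak a_\sigma\oplus PR[z]$ for a submodule $\mathfrak a_\sigma\subset\mathcal A$. The polynomial $P$ is color-symmetric, so our part of $B(g)$ equals
\[
\mathcal X\otimes_\C{\textstyle\bigwedge_\C}(P\,\C[z]),\qquad\mathcal X=\Alt\sum_\sigma Z_\sigma{\textstyle\bigwedge}\mathfrak a_\sigma .
\]
Wedging with $Pz^r$ amounts to appending a letter of color $k$ on the right. Therefore
\begin{equation}\label{eq:HK}
H_g=K_g\,E(Y),\qquad E(Y)=\prod_{r\ge0}(1+t^{2r+1}Y),
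\end{equation}
where $K_g$ is the sum of the characters of the spaces $\mathcal X$.

For $\s'$, wedging with $Pz^r$ appends a letter on the left. Hence
\begin{equation}\label{eq:HK'}
H'_{g'}=E(Y^{-1})\,K'_{g'},
\end{equation}
where $K'_{g'}$ is formed from $\mathcal X'=\Alt\sum_\sigma Z'_\sigma\bigwedge\mathfrak a'_\sigma$, and $\mathfrak a'_\sigma\subset\mathcal A$ is the image of the ideal generated by the $P'_p$.

\emph{Step 3: dual lattices.}
We claim that $\mathfrak a_\sigma$ and $\mathfrak a'_\sigma$ have $R$-bases $z^rP_{s-1}$ and $z^rP'_s$, respectively, where $s$ is positive and $0\le r<n_s$.

For positive $s$ we have $\pi_sP_{s-1}=P_s$. Each $P_p$ is a multiple of $P_{s-1}$ for the first positive $s>p$, or of $P$ if there is no such $s$. By descending induction, the first family spans $\mathfrak a_\sigma$. The second family spans $\mathfrak a'_\sigma$ by the same argument in the reverse order.

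Filter $\mathcal A$ by the ideals generated by $\prod_{s'<s,\,n_{s'}>0}\pi_{s'}$. The successive quotients are $R[z]/(\pi_s)$, and the first family is block triangular for this filtration. Its determinant relative to $1,z,\dots,z^{\rho-1}$ is therefore
\[
D_\sigma=\pm\prod_{s<_\sigma s',\ n_s>0>n_{s'}}(z_s-z_{s'})^{n_s|n_{s'}|}.
\]

Over the fraction field of $R$, let $(f|h)$ be the sum of the residues of $fh/(PN)$ at the roots of $P$. This is a symmetric form on $\mathcal A$. For positive $s,s'$ we have $P_{s-1}P'_{s'}/(PN)=P_{s-1}/P_{s'}$.
\begin{itemize}
\item If $s'<s$, this function has no pole at a root of $P$.
\item If $s'\ge s$, it has a monic denominator dividing $P$, so the pairing takes values in $R$.
\item If $s'=s$, it equals $1/\pi_s$, which gives a unimodular block.
\end{itemize}
So the two families are bases of mutually dual lattices.

\emph{Step 4: $K_g=K'_{g'}$.}
Contraction with $1\wedge z\wedge\dots\wedge z^{\rho-1}$ defines an isomorphism $\Theta:\bigwedge^{a'}\to\bigwedge^a$ over the fraction field, for $a+a'=\rho$. It commutes with color-preserving permutations. By Step 3,
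\[
\Theta\bigl({\textstyle\bigwedge^{a'}}\mathfrak a'_\sigma\bigr)=D_\sigma^{-1}{\textstyle\bigwedge^a}\mathfrak a_\sigma .
\]

The pairing $\langle\beta_s,\beta_{s'}\rangle$ changes under mutation only when one letter is positive and the other negative. If $n_s>0>n_{s'}$, it changes from some $\lambda$ to $\lambda+\kappa$, where $\kappa=n_s|n_{s'}|$. The exponent of $z_s-z_{s'}$ in $Z'_\sigma/(Z_\sigma D_\sigma)$ is $[\lambda+\kappa]_+-[\lambda]_+-\kappa$ if $s<_\sigma s'$, and $[-\lambda-\kappa]_+-[-\lambda]_+$ otherwise. Both numbers equal $\frac12(|\lambda+\kappa|-|\lambda|-\kappa)$. Hence $Z'_\sigma=\pm CZ_\sigma D_\sigma$ for a color-symmetric rational function $C$ which does not depend on $\sigma$. It follows that $C^{-1}\Theta$ maps $\mathcal X'$ isomorphically onto $\mathcal X$.

We check that this map preserves the monomials \eqref{eq:degree}. The exponents of $X$ agree, since $\sum\beta'_s-a'b_k=\sum\beta_s+ab_k$. Let $\Sigma$ and $\Sigma'$ be the sums of $|\langle\cdot,\cdot\rangle|$ over pairs of the fixed letters in the two seeds. Then $2\deg C=\Sigma'-\Sigma-\rho\nu$. The form $(\cdot|\cdot)$ lowers degrees by $\rho+\nu-1$. So an element of degree $D'$ is sent to one of degree $D$, where
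\[
2D=2D'+\rho(\rho-1)-2a'(\rho+\nu-1)-(\Sigma'-\Sigma-\rho\nu).
\]
The exponents of $t$ differ by
\[
2(D-D')+\Sigma'-\Sigma-(a-a')(\rho+\nu-1)=(\rho-a-a')(\rho+\nu-1)=0.
\]

\emph{Step 5: conclusion.}
By \eqref{eq:HK}, \eqref{eq:HK'} and Step 4,
\[
H_0'^{\,-1}H'_{g'}=K_0^{-1}K_g,\qquad H_0^{-1}H_g=E(Y)^{-1}\bigl(K_0^{-1}K_g\bigr)E(Y).
\]
All $k$-strings of $K_g$ are finite, and $K_0$ equals $1$ plus terms involving letters of other colors. So $K_0^{-1}K_g$ is the same series in both completions, and its $k$-strings are finite. This proves finiteness of the strings of $\chi_{\s'}(g')$. Every seed is the mutation at $k$ of some seed, and $g\mapsto g'$ is bijective, so the same holds for $\chi_\s(g)$.

We have $E(Y)^{-1}X^mE(Y)=E(Y)^{-1}E(t^{2m_k}Y)X^m$. The factor in front of $X^m$ is a product of $|m_k|$ binomials or of their inverses, and it equals $(1+Y)^{-m_k}$ at $t=1$. Clearing denominators in each string and applying Proposition~\ref{prop:ratio} gives the formula. Finally, if $\ast$ is the only fixed letter, then $\mathcal X$ is the exterior algebra of $\C[z]/(z^{[g_k]_+})$. This gives the last assertion.
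\end{proof}

\section{Reflections as mutation sequences}\label{sec:reflections}

This section is where the finiteness of the root system enters.

A \emph{weighted quiver} is a quiver with a real number $\theta_j$ at each vertex. A \emph{positive mutation} is a mutation at a vertex $k$ with $\theta_k>0$, under which the weights change like the vectors in \eqref{eq:mutation}:
\[
\theta'_k=-\theta_k,\qquad\theta'_j=\theta_j+[b_{kj}]_+\theta_k .
\]
It commutes with restriction to any full subquiver containing $k$.

\begin{definition}
A weighted quiver is \emph{attainable} if each of its finite full weighted subquivers is also a full weighted subquiver of some finite weighted quiver obtained by positive mutations from one whose weights are all positive.
\end{definition}

We will use the following principle, which follows from the compatibility with restriction. Suppose that $\Gamma_1$ is attainable. Suppose also that every finite piece of $\Gamma_2$ occurs in a weighted quiver obtained by positive mutations from a finite piece of $\Gamma_1$. Then $\Gamma_2$ is attainable.

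For a base $\Pi$ and a real linear form $\theta$ on the root lattice, let $\Gamma(\Pi,\theta)$ be the quiver $\Gamma(\Pi)$ with weight $\theta(\alpha)$ at each vertex $(\alpha,a)$.

\subsection{Isotropic roots}

\begin{lemma}\label{lem:odd}
Let $\alpha\in\Pi$ be isotropic, with $\theta(\alpha)>0$. If $\Gamma(\Pi,\theta)$ is attainable, then so is $\Gamma(r_\alpha\Pi,\theta)$.
\end{lemma}
\begin{proof}
The vertices $(\alpha,a)$ are pairwise non-adjacent. Mutate at all of them; only finitely many affect a given finite piece. The weight of $(\alpha,a)$ changes sign. The weight of $(\beta,a)$ increases by $\theta(\alpha)$ exactly when $(\alpha,\beta)\ne0$. This agrees with (R4).

In \eqref{eq:c}, the entries $c_{\alpha\beta}$ change sign. If $\beta$ and $\gamma$ are both non-orthogonal to $\alpha$, possibly with $\beta=\gamma$, then
\[
c'_{\beta\gamma}=c_{\beta\gamma}+\{(\alpha,\beta)+(\alpha,\gamma)\}.
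\]
The other entries are unchanged. We must check that $c'_{\beta\gamma}$ is the entry \eqref{eq:c} for the simple roots $\beta+\alpha$ and $\gamma+\alpha$.

Let $\beta\ne\gamma$, and put $x=(\beta,\gamma)$ and $x'=(\alpha,\beta+\gamma)$. We need $\{x\}+\{x'\}=\{x+x'\}$, which holds when one of $x$, $x'$, $x+x'$ is zero. Suppose that $x,x'\neq0$. Then $\beta+\gamma$ is a root by (R1), while $\beta+\gamma-\alpha$ is not, since its coefficients have mixed signs. Applying (R3) twice, $\beta+\gamma+\alpha$ is a root and $\beta+\gamma+2\alpha$ is not. By (R1) for $r_\alpha\Pi$, we get $x+x'=(\beta+\alpha,\gamma+\alpha)=0$.

Let $\beta=\gamma$. If $\beta$ is isotropic, then $\beta+\alpha$ is even of norm $2(\alpha,\beta)$, as required. Otherwise put $x=(\beta,\beta)$ and $n=n_{\beta\alpha}\ge1$, so that $c'_{\beta\beta}=c_{\beta\beta}-\{nx\}$. The root $\beta+\alpha$ has norm $(1-n)x$. If $n\ge2$, then (R2) for this root shows that $n/(n-1)$ is an integer, so $n=2$. Three cases remain.
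\begin{itemize}
\item $\beta$ is even and $n=1$. Then $c'_{\beta\beta}=0$, and $\beta+\alpha$ is isotropic.
\item $\beta$ is even and $n=2$. Then $c'_{\beta\beta}=\{-2x\}-\{-x\}$, and $\beta+\alpha$ is black of norm $-x$.
\item $\beta$ is black and $n=2$. Then $c'_{\beta\beta}=\{-x\}$, and $\beta+\alpha$ is even of norm $-x$.
\end{itemize}
Each case agrees with \eqref{eq:c}.
\end{proof}

\subsection{Non-isotropic roots}
Even and black roots are both handled by sweeping along lines of vertices.

\begin{lemma}\label{lem:sweep}
Let $(\Gamma,\theta)$ be an attainable weighted quiver, and let $L$ be a set of vertices on which $\theta$ is a constant $c>0$. Assume that:
\begin{itemize}
\item[(a)] the full subquiver on $L$ is a disjoint union of lines $(e_r)_{r\in\Z}$, with $b_{e_{r+1}e_r}=1$ and no other arrows;
\item[(b)] for every vertex $j\notin L$, either $j$ is not adjacent to $L$, and we put $n_j=0$, or there are a line and integers $p$ and $n_j\geq1$ with $b_{e_rj}=\delta_{r,p}-\delta_{r,p+n_j}$, and $j$ is adjacent to no other line.
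\end{itemize}
Then $\Gamma$ is attainable with the weights $-c$ on $L$ and $\theta_j+n_jc$ for $j\notin L$.
\end{lemma}
\begin{proof}
Identify vertices with the vectors of a seed. Given a finite piece, choose long enough segments in the relevant lines, and mutate along each segment in increasing order of $r$.

At the mutation at $e_r$, we have $\langle e_{r+1},e_r\rangle=\langle-e_{r-1},e_r\rangle=-1$. So no other vector of $L$ changes, and all these mutations are positive. A vector $j$ as in (b) receives $e_p$. Since $\langle e_r,e_{r+1}\rangle=1$, it then receives $e_{p+1},\dots,e_{p+n_j-1}$ in turn, and nothing afterwards. The final vectors are $-e_r$ and
\[
j'=j+\sum_{p\le r<u}e_r,\qquad u=p+n_j ,
\]
and they have the stated weights.

It remains to show that $e_r\mapsto-e_{r-1}$, $j\mapsto j'$ preserves the form. Telescoping gives $\langle j',e_r\rangle=\delta_{r,u-1}-\delta_{r,p-1}$, so $\langle j',-e_{r-1}\rangle=\langle j,e_r\rangle$. Let $i$ be attached to the same line, with endpoints $\tilde p<\tilde u$. Then
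\[
\langle j',i'\rangle-\langle j,i\rangle
=\mathbf 1_{\tilde p<u\le\tilde u}-\mathbf 1_{\tilde p<p\le\tilde u}-\mathbf 1_{p\le\tilde p<u}+\mathbf 1_{p\le\tilde u<u}.
\]
This vanishes, as one sees by writing $\mathbf 1_{\tilde p<r\le\tilde u}=\mathbf 1_{\tilde p<r}-\mathbf 1_{\tilde u<r}$ and $\mathbf 1_{p\le r<u}=\mathbf 1_{r<u}-\mathbf 1_{r<p}$. If $i$ and $j$ are not attached to a common line, their pairing clearly does not change.
\end{proof}

\begin{lemma}\label{lem:even}
Let $\alpha\in\Pi$ be non-isotropic, with $c=\theta(\alpha)>0$. If $\Gamma(\Pi,\theta)$ is attainable, then so is $\Gamma(r_\alpha\Pi,\theta)$.
\end{lemma}
\begin{proof}
The reflection $r_\alpha$ preserves the form and the parities. So $\Gamma(r_\alpha\Pi,\theta)$ is $\Gamma(\Pi)$ with weights $-c$ at $(\alpha,a)$ and $\theta(\beta)+n_{\alpha\beta}c$ at $(\beta,a)$. Put $x=(\alpha,\alpha)$.

If $\alpha$ is even, apply Lemma~\ref{lem:sweep} to $L=\{\alpha\}\times\C^\times$, with lines $e_r=(\alpha,q^{rx}a)$. Since $c_{\alpha\beta}=\{-n_{\alpha\beta}x/2\}$, condition (b) holds with $n_j=n_{\alpha\beta}$.

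If $\alpha$ is black, split $\{\alpha\}\times\C^\times$ into two sets $L_0,L_1$ which are interchanged by multiplication by $q^x$. By \eqref{eq:c}, each is a union of lines of step $q^{2x}$. Each vertex of one set is attached to the other set with $n_j=1$. If $n_{\alpha\beta}\ne0$, then each $(\beta,a)$ is attached to exactly one of the two sets, with $n_j=n_{\alpha\beta}/2$.

Apply Lemma~\ref{lem:sweep} to $L_0$, then to $L_1$, then to $L_0$ again. The weights on $(L_0,L_1)$ become
\[
(c,c)\to(-c,2c)\to(c,-2c)\to(-c,-c).
\]
The weight of $(\beta,a)$ increases by $\frac12n_{\alpha\beta}(c+c)$ if it is attached to $L_0$, and by $\frac12n_{\alpha\beta}\cdot2c$ if it is attached to $L_1$. Both equal $n_{\alpha\beta}c$.
\end{proof}

We can now move through the whole root system.

\begin{theorem}\label{thm:attainable}
For every base $\Pi$ and every $\theta$ which vanishes on no root, $\Gamma(\Pi,\theta)$ is attainable.
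\end{theorem}
\begin{proof}
Start from the base $\Pi'$ of the positive system $\{\theta>0\}$. All weights of $\Gamma(\Pi',\theta)$ are positive, so it is attainable. As long as $\Pi'\ne\Pi$, choose $\alpha\in\Pi'$ which is negative for $\Pi$, and replace $\Pi'$ by $r_\alpha\Pi'$.

By (R4), the finite set of roots which are positive for $\Pi'$ and negative for $\Pi$ shrinks at each step. So the process ends at $\Pi$. This set is initially contained in $\{\theta>0\}$, so $\theta(\alpha)>0$ at every step. Lemmas~\ref{lem:odd} and~\ref{lem:even} therefore apply throughout.
\end{proof}

\section{The Grothendieck ring}\label{sec:ring}

\subsection{Expansions in a finite seed}
A series supported in a finite union $C$ of cones for $\s$ has a unique expansion $\sum_{g\in C}c_g\chi_\s(g)$, by triangularity. The expansion does not depend on $C$. We first show that it is compatible with mutation.

\begin{lemma}\label{lem:expansion}
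Let $\s'$ be the mutation of $\s$ at $k$. Let $u,u'$ be Laurent polynomials with $u'_c=u_c(1+Y)^{m_k}$ for all cosets $c=m+\Z b_k$. If $u=\sum c_g\chi_\s(g)$, then the expansion of $u'$ is $\sum c_g\chi_{\s'}(g')$.
\end{lemma}
\begin{proof}
Let $C$ and $C'$ be finite unions of cones, for $\s$ and $\s'$ respectively, which contain the supports of $u$ and $u'$. Order the cosets by a linear form equal to $0$ on $b_k$ and to $1$ on the other $b_j$. Let $c$ be a lowest coset with $u_c\ne0$. Since $u_c$ and $u'_c$ are both Laurent polynomials, there are finitely many nonzero integers $a_g$, $g\in c$, with
\[
u_c=\sum a_gX^g(1+Y)^{[-m_k]_+},\qquad u'_c=\sum a_gX^g(1+Y)^{[m_k]_+}.
\]
Order the coset by the exponent of $Y$. The first of these $g$ occurs in $u_c$, so they all lie in $C$. The last of the $g'$ occurs in $u'_c$, so they all lie in $C'$.

Subtract $\sum a_g\chi_\s(g)$ from $u$ and $\sum a_g\chi_{\s'}(g')$ from $u'$. By Theorem~\ref{thm:mutation}, this removes the coset $c$ and changes only higher cosets. The remainders are supported in $C$ and $C'$, have finite strings, and satisfy the same relation. We repeat. Each coset is reached after finitely many steps, so we obtain both expansions with the same coefficients.
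\end{proof}

For a linear form $\theta:M\to\mathbb R$, let $\nu_\theta(u)$ be the infimum of $\theta$ on the support of $u$. We use the following result of Berenstein, Fomin and Zelevinsky \cite[Corollary~1.9]{BFZ}. If the extended exchange matrix has full rank, then a Laurent polynomial which remains Laurent after each single mutation is Laurent in every seed. Remaining Laurent after the mutation at $k$ is exactly the screening condition at $k$.

\begin{proposition}\label{prop:valuation}
Let $\s_0,\dots,\s_N=\s$ be successive mutations, each at a vertex whose vector has $\theta>0$. Assume that $\theta>0$ on all vectors of $\s_0$. Let $u=\sum c_g\chi_\s(g)$ be a Laurent polynomial satisfying all screening conditions of $\s$. Then
\[
\nu_\theta(\chi_\s(g))\ge\nu_\theta(u)\qquad\text{whenever }c_g\ne0.
\]
\end{proposition}
\begin{proof}
By \cite{BFZ}, $u$ corresponds to a Laurent polynomial $u_0$ in $\s_0$, and to Laurent polynomials in all intermediate seeds. By Lemma~\ref{lem:expansion}, $u_0=\sum c_g\chi_{\s_0}(g_0)$, where $g_0$ corresponds to $g$ under the successive bijections $g\mapsto g'$.

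If $\theta(b_k)>0$, then multiplying a string by a power of $1+Y$ does not change its $\theta$-lowest term. Hence $\nu_\theta(u)=\nu_\theta(u_0)$. By Theorem~\ref{thm:mutation}, also $\nu_\theta(\chi_\s(g))=\nu_\theta(\chi_{\s_0}(g_0))$, and this equals $\theta(g_0)$ because $\theta>0$ on $\s_0$. If $c_g\ne0$, then $g_0$ lies in a cone for $\s_0$ based at a point of the support of $u_0$. Therefore $\theta(g_0)\ge\nu_\theta(u_0)$.
\end{proof}

\subsection{Proofs of Theorems A and B}
We return to $\Gamma$, and write $B=(b_{kl})$. The screening conditions hold separately on each coset of the group generated by the $y_k$. So $\W$ is spanned by its elements of the form $u=\Psi P$, where $P$ is a polynomial in the $y_k$. Put $g=g(\Psi)$. By Theorem~\ref{thm:qchar} and induction on $|v|$, there is a unique formal expansion
\begin{equation}\label{eq:expand}
u=\sum_vc_v\,\chi_q(L(\Psi y^v)),\qquad\text{that is,}\qquad P=\sum_vc_v\,y^vF^\Gamma_{g+Bv},
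\end{equation}
and it has finitely many terms for each value of $|v|$. Put $\wt(v)=\sum v_{(i,a)}\alpha_i$.

\begin{theorem}\label{thm:hull}
Let $u=\Psi P\in\W$. Suppose that $c_v\ne0$ and that $\Psi y^{v+w}$ is an $\ell$-weight of $L(\Psi y^v)$. Then $\wt(v+w)$ lies in the convex hull of the $\wt(e)$ for which $y^e$ occurs in $P$.
\end{theorem}
\begin{proof}
Let $\theta$ be a linear form which vanishes on no root. Such forms are dense, so it suffices to show that $\theta(\wt(v+w))\ge\min_e\theta(\wt(e))$.

Choose a finite set $W$ of vertices containing the supports of $v$, of $w$, and of all monomials of $P$. By Theorem~\ref{thm:attainable}, the weighted subquiver of $\Gamma(\Pi,\theta)$ on $W$ is a full weighted subquiver of a finite weighted quiver $Q$ obtained by positive mutations from one with positive weights. Let $\s$ be the principal seed of $Q$, and extend the weights of $Q$ to a linear form $\theta$ on $M$. Inverting the mutations gives seeds $\s_0,\dots,\s_N=\s$ as in Proposition~\ref{prop:valuation}.

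Choose $m\in M$ with $m_k=g_k$ for $k\in W$, and with $m_k$ very large at the other vertices of $Q$. Put $\tilde u=X^mP|_{y_k=X^{b_k}}$. For $k\in W$, the screening condition for $\tilde u$ is the same as for $u$. For $k\notin W$ it is vacuous, because every exponent $m'$ of $\tilde u$ has $m'_k\geq0$. So Proposition~\ref{prop:valuation} applies to $\tilde u$.

Set $y_k=0$ for $k\notin W$, both in the expansion of $\tilde u$ and in \eqref{eq:expand}. Each becomes the expansion of $P$ for the subquiver on $W$. Hence $\chi_\s(m+\sum v_kb_k)$ occurs in $\tilde u$ with coefficient $c_v\neq0$, and it contains the monomial $X^{m+\sum(v_k+w_k)b_k}$. Proposition~\ref{prop:valuation} gives
\[
\theta(m)+\theta(\wt(v+w))\ge\nu_\theta(\tilde u)=\theta(m)+\min_e\theta(\wt(e)).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
The map $\chi_q:\bigoplus_\mu K_0(\U^\mu\text{\rm-mod})\to\Z[\rr]$ is injective, and its image is $\W$. Moreover, $L(\Psi)$ is finite-dimensional if and only if $\Psi P\in\W$ for some polynomial $P$ in the $y_k$ with nonzero constant term.
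\end{theorem}
\begin{proof}
Injectivity follows from Theorem~\ref{thm:qchar} and Lemma~\ref{lem:rank}, by triangularity.

Let $L(\Psi)$ be finite-dimensional and let $k$ be a vertex. Choose a finite full subquiver containing $k$ and all variables of the polynomial $F^\Gamma_{g(\Psi)}$. Theorem~\ref{thm:mutation} for this subquiver shows that $\chi_q(L(\Psi))$ satisfies the screening condition at $k$. So the image lies in $\W$.

Conversely, let $u=\Psi P\in\W$. By Theorem~\ref{thm:hull}, we have $|v|+|w|\le\deg P$ whenever $c_v\neq0$ and $y^w$ occurs in $F^\Gamma_{g+Bv}$. There are finitely many terms in each degree. So \eqref{eq:expand} is a finite sum, and every module in it is finite-dimensional. Finally, $c_0$ is the constant term of $P$, which gives the last assertion.
\end{proof}

Multiplication by $y_k$ preserves the shift. It also preserves the products $\Psi_i(0)\Psi_i(\infty)$ when $\mu=0$. Theorem~\ref{thm:main} therefore restricts to the ordinary quantum loop superalgebra, which is the quotient of $\U^0$ by the relations $\phi^+_{i,0}\phi^-_{i,0}=1$.

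\begin{corollary}\label{cor:unshifted}
The $q$-characters of finite-dimensional modules over the quantum loop superalgebra of $\g$ span the ring of those elements of $\W$ whose terms $\Psi$ satisfy $\Psi_i(0)\Psi_i(\infty)=1$ for all $i$.
\end{corollary}

\subsection{The cluster structure}
Let $T=(\C^\times)^I$ be the group of constant $\ell$-weights. The map $\Psi\mapsto g(\Psi)$ sends $\rr$ onto the free abelian group on the vertices of $\Gamma$, with kernel $T$. By Lemma~\ref{lem:rank}, the group generated by the $y_k$ meets $T$ trivially. Since $T$ is divisible, there is a splitting whose image contains all $y_k$. It gives
\[
\Z[\rr]=\Z[T]\otimes\Z[\mathsf x_k^{\pm1}],\qquad y_l=\prod_k\mathsf x_k^{b_{kl}}.
\]
Take the $\mathsf x_k$ as initial cluster variables for $\Gamma$. Let $\mathsf U(\Gamma)$ be the ring of elements which are Laurent in every seed reached by finitely many mutations.

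\begin{theorem}\label{thm:cluster}
We have $\W=\Z[T]\otimes\mathsf U(\Gamma)$. Every cluster monomial is the $q$-character of a finite-dimensional simple module.
\end{theorem}
\begin{proof}
The screening condition at $k$ says that an element is Laurent after the mutation at $k$. A given element and a given mutation sequence involve finitely many vertices. Freezing the other vertices leaves a matrix of full rank, by Lemma~\ref{lem:rank}. The first assertion now follows from \cite[Corollary~1.9]{BFZ}.

By the separation formula \cite{FZ}, a cluster monomial equals $\mathsf x^gF(y)$, where $g$ and $F$ may be computed with principal coefficients for any sufficiently large finite full subquiver $Q$. In its own seed $\s_1$ it is a monomial $X^h$ with all $h_j\ge0$. We have $\chi_{\s_1}(h)=X^h$, because $z^hS_+\subset S_+$ is orthogonal to $S$ by Lemma~\ref{lem:perp}. Theorem~\ref{thm:mutation}, applied along the mutation sequence, gives $F=F^Q_g$. This holds for all large $Q$, so $F=F^\Gamma_g$. By Theorem~\ref{thm:qchar}, the cluster monomial is $\chi_q(L(\mathsf x^g))$.
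\end{proof}

\begin{remark}
The results concern the current presentation. We neither use nor prove its equivalence with the Drinfeld--Jimbo presentation; see \cite{HLL,DM} for the status of that question. The ring structure on the Grothendieck group is the one for which $\chi_q$ is multiplicative. We do not claim that $\mathsf U(\Gamma)$ is generated by its cluster variables.
\end{remark}

\appendix

\section{The residue form of a simple module}\label{app:residue}

This appendix proves Theorem~\ref{thm:qchar}.

For a word $\mathbf i\in I^n$ and a Laurent polynomial $f(z_1,\dots,z_n)$, let $x^-(\mathbf i,f)$ and $x^+(\mathbf i,f)$ be the constant terms of
\[
f\cdot x^-_{i_n}(z_n)\cdots x^-_{i_1}(z_1)\qquad\text{and}\qquad f\cdot x^+_{i_1}(z_1)\cdots x^+_{i_n}(z_n).
\]
The vectors $x^-(\mathbf i,f)\omega$ span the part $L_n$ of $L(\Psi)$ of depth $n$. By simplicity, a combination of them is zero if and only if it is killed by all $x^+(\mathbf j,h)$ of length $n$. So $L_n$ is the quotient of the space of pairs $(\mathbf i,f)$ by the radical of the pairing $x^+(\mathbf j,h)x^-(\mathbf i,f)\omega\in\C\omega$.

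\medskip\noindent\textbf{An integral formula.}
By \eqref{eq:cartan} and \eqref{eq:mixed}, a mode of $x_j^+$ acts on $x^-(\mathbf i,f)\omega$ as a sum over the positions $p$ with $i_p=j$. The term for $p$ deletes that letter, with the sign obtained by passing the later letters. It multiplies the test function by a power of $z_p$ and by $\kappa_j\Psi_j(z_p)\prod_{p'<p}\gamma_{ji_{p'}}(z_p,z_{p'})$. It then integrates $z_p$ over the boundary of an annulus containing all nonzero poles.

Call a bijection $\pi$ from the positions of $\mathbf i$ to those of $\mathbf j$ a \emph{matching} if it preserves nodes, and put $f^\pi=f(z_{\pi(1)},\dots,z_{\pi(n)})$. A pair $c<c'$ is \emph{concordant} if $\pi^{-1}(c)<\pi^{-1}(c')$, and \emph{discordant} otherwise. Iterating, we find that the pairing equals $\prod_c\kappa_{j_c}$ times
\begin{equation}\label{eq:integral}
\sum_\pi\oint h\,f^\pi\prod_c\Psi_{j_c}(z_c)\prod_{\text{concordant}}\gamma_{j_{c'}j_c}(z_{c'},z_c)\prod_{\text{discordant}}(-1)^{|j_c||j_{c'}|}\prod_c\frac{dz_c}{2\pi\sqrt{-1}\,z_c}.
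\end{equation}
Here $z_c$ runs over the boundary of an annulus $\mathcal R_c$. The annulus $\mathcal R_1$ contains the nonzero poles of $\Psi$, and $\mathcal R_{c+1}$ is much larger than $\mathcal R_c$.

\medskip\noindent\textbf{Localization.}
The only poles in $z_1$ inside $\mathcal R_1$ are those of $\Psi$, so we replace $\partial\mathcal R_1$ by small circles around them. The poles in $z_2$ inside $\mathcal R_2$ then lie near finitely many points. We replace $\partial\mathcal R_2$ by circles around these points which are small, but much larger than the previous ones. We continue in this way.

Thus \eqref{eq:integral} becomes a finite sum, over points $(a_c)\in(\C^\times)^n$, of iterated residues in the region $|u_1|\ll\dots\ll|u_n|$, where $z_c=a_c(1+u_c)$. Each residue depends on finite jets of $f$ and $h$.

A point refines the word $\mathbf j$ to the word $((j_c,a_c))_c$ in the vertices of $\Gamma$. A matching then refines $\mathbf i$ to a word with the same content $v$. Laurent polynomials realize arbitrary finite jets at finitely many points. Hence $L_n$ is a finite direct sum of finite-dimensional spaces $L_v$, $|v|=n$. Here $L_v$ is the space of power series attached to words of content $v$, modulo the radical of the local residue pairing.

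The current $\phi_i^\pm(z)$ multiplies $f$ by the expansion of $\Psi_i(z)\prod_c\gamma_{ii_c}(z,z_c)$. So it acts on $L_v$ with the single eigenvalue $(\Psi y^v)_i$. It remains to prove that $\dim L_v=r_{g(\Psi)}(v)$.

\medskip\noindent\textbf{Removing the units.}
In the same notation, the form \eqref{eq:gram} twisted by $z^g$ is a sum over matchings of words in the vertices of $\Gamma$. Write $\zeta_{kl}(u,u')=(u-u')^{[b_{lk}]_+}$. A concordant pair with vertices $k,l$ and variables $u,u'$ contributes $\zeta_{kl}(u,u')/\zeta_{lk}(u',u)$. A discordant pair contributes $(-1)^{\delta_{kl}}$.

Let $k=(i,a)$ and $l=(j,a')$. By the definition of $b_{lk}$,
\[
\gamma_{ji}\bigl(a'(1+u'),a(1+u)\bigr)=\eta_{kl}(u,u')\,\frac{\zeta_{kl}(u,u')}{\zeta_{lk}(u',u)}
\]
for an invertible power series $\eta_{kl}$. Put $\epsilon_{kl}=(-1)^{|i||j|+\delta_{kl}}$ and $\xi_{kl}=\epsilon_{kl}\eta_{kl}$. By \eqref{eq:gamma},
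\[
\xi_{kl}(u,u')\,\xi_{lk}(u',u)=1,\qquad\xi_{kk}(u,u)=1 .
\]

Choose invertible series $p_{kl}$ with $p_{kl}(u,u')=\xi_{kl}(u,u')p_{lk}(u',u)$. For $k\ne l$, take $p_{kl}=\xi_{kl}$ and $p_{lk}=1$ for one ordering of the pair. For $k=l$, take $p_{kk}=1+\xi_{kk}$. Put $\tilde p_{kl}(u,u')=\epsilon_{kl}/p_{lk}(u',u)$. Then
\[
p_{kl}(u,u')\tilde p_{kl}(u,u')=\eta_{kl}(u,u'),\qquad p_{kl}(u,u')\tilde p_{lk}(u',u)=\epsilon_{kl}.
\]

In \eqref{eq:gram}, multiply $h$ by the product of the $p$'s over the ordered pairs of its word. Multiply $f$ by the product of the $\tilde p$'s over the ordered pairs of its word. Each concordant pair acquires the factor $\eta_{kl}$, and each discordant pair acquires $\epsilon_{kl}$. These are exactly the factors needed to obtain \eqref{eq:integral}.

Finally, $\Psi_i(z)\,dz/z$ equals $u^{g_k(\Psi)}du$ times a unit, which we absorb into $h$. So the two pairings differ by invertible changes of the test functions, and they have the same rank. \qed

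\section{Freeness and orthogonality}\label{app:shuffle}

This appendix proves the two lemmas used in Proposition~\ref{prop:ratio}. The quiver is finite.

\begin{lemma}\label{lem:free}
The left $S$-module $B(g)$ is free on homogeneous generators, and $B(g)\cap(S_+*\hS)=S_+*B(g)$.
\end{lemma}
\begin{proof}
For $G\in\hS_v$, let $s$ be the first letter of color $j$, and write $z=z_s$. Define
\[
\partial_j(z)G=G\Big/\prod_{s'\neq s}\zeta(s,s'),
\]
expanded in $z^{-1}$, and put $\partial_j(z)G=0$ if $v_j=0$. Sorting the terms of a shuffle product by the factor which contains $s$ gives
\begin{equation}\label{eq:leibniz}
\partial_j(z)(G*G')=\partial_j(z)G*G'+\varphi_j(z)G*\partial_j(z)G'.
\end{equation}
Here $\varphi_j(z)G=(-1)^{v_j}G\prod_{s'}\zeta(s',s)/\zeta(s,s')$, where $s$ is a new letter of color $j$ and $s'$ runs over the letters of $G$.

The coefficients of $\varphi_j(z)$ are multiplications by color-symmetric polynomials. So by \eqref{eq:leibniz}, the coefficients of $\partial_j(z)$, which we call \emph{modes}, preserve $S$, $z^gS$ and $B(g)$. A mode lowers the length $|v|$ by one. If $v\ne0$, no nonzero element of $S_v$ is killed by all modes.

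Let $V$ be a quotient of two graded left $S$-submodules of $\hS$ which are stable under the modes. We claim that $V$ is free. Choose homogeneous elements $u_\alpha$ lifting a basis of $V/S_+*V$. They generate $V$. Suppose that $\sum a_\alpha*u_\alpha=0$ is a nontrivial homogeneous relation, and let $n$ be the largest length of a $u_\alpha$ which occurs in it.

Pass to the quotient of $V$ by the submodule generated by all elements of length less than $n$. This submodule is stable under the modes, by \eqref{eq:leibniz}. In the quotient, the $u_\alpha$ of length $n$ are linearly independent, and $\partial_j(z)(a*u_\alpha)=\partial_j(z)a*u_\alpha$. The corresponding $a_\alpha$ all have the same length. Some product of modes sends them to scalars which are not all zero. This is a contradiction, and the claim follows.

Apply the claim to $B(g)$ and to $\hS/B(g)$. The first is free. Since the second is free, $B(g)$ is a direct summand of $\hS$ as a left $S$-module. This gives the second assertion.
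\end{proof}

We use the first main theorem of Negu\c t \cite{N1}, which holds in characteristic zero for arbitrary $\zeta$-functions. In our notation it reads as follows:

\smallskip
\emph{Let $G$ be an alternating Laurent polynomial. Suppose that $\sum_\sigma\Res_\sigma(f_\sigma G/Z_{\bar\sigma})=0$ for all Laurent polynomials $f_\sigma$ with $\sum_\sigma\Alt(f_\sigma Z_\sigma)=0$. Then $G\in\hS_v$.}
\smallskip

To pass to the notation of \cite{N1}, divide by the Vandermonde determinant of each color, and absorb into the $f_\sigma$ the monomials by which $(z-w)^b$ differs from $(1-w/z)^b$.

\begin{lemma}\label{lem:perp}
The orthogonal complement of $S$ in $\hS$ is $S_+*\hS$.
\end{lemma}
\begin{proof}
The space $S_+*\hS$ is spanned by the $\Alt(hZ_\tau)$ such that $h$ has no negative powers of the first variable of $\tau$. If $G$ is a polynomial, then the expansion of $hG/Z_{\bar\tau}$ has no negative powers of that variable either. So \eqref{eq:form} vanishes, and $S_+*\hS\subset S^\perp$.

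For the converse, let $\lambda$ be a linear form on $\hS_v$ which is supported in one degree and vanishes on $S_+*\hS$. It suffices to find $G\in S_v$ with $\lambda=(G,\cdot)$. Define formal distributions
\[
\lambda_\sigma=\sum_r\lambda\bigl(\Alt(z^rZ_\sigma)\bigr)z^{-r-1},
\]
where $r$ runs over all integer exponent vectors for the letters. Then $\lambda_\sigma$ has no negative powers of the first variable of $\sigma$.

The distribution $G=Z_{\bar\sigma}\lambda_\sigma$ represents $f\mapsto\lambda(\Alt(fZ_\sigma Z_{\bar\sigma}))$. So it is alternating and independent of $\sigma$. Taking $\sigma$ to begin with each letter in turn shows that $G$ has no negative powers. Being homogeneous, $G$ is a polynomial.

Next we show that $\lambda_\sigma$ is an iterated Laurent series in the region defining $\Res_\sigma$. Let $\tau$ be obtained from $\sigma$ by moving a letter $s$ to the front. Then
\[
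\lambda_\sigma\prod_{s'<_\sigma s}\zeta(s,s')=\lambda_\tau\prod_{s'<_\sigma s}\zeta(s',s),
\]
and the right-hand side has no negative powers of $z_s$. The product on the left is a power of $z_s$ plus terms divisible by earlier variables. We use induction on the position of $s$, and then on the exponents of the earlier variables. It shows that, once those exponents are fixed, the exponent of $z_s$ in $\lambda_\sigma$ is bounded below, as required.

It follows that $\lambda_\sigma$ is the expansion of $G/Z_{\bar\sigma}$ in that region. Thus $\lambda(\Alt(fZ_\sigma))=\Res_\sigma(fG/Z_{\bar\sigma})$. By Negu\c t's theorem, $G\in\hS_v$, and $\lambda=(G,\cdot)$.

Finally we show that $G\in S_v$. For large $l$ we have $\prod_sz_s^l\cdot G\in S_v$. The space $S_v$ is stable under simultaneous translation of all variables. So for an indeterminate $c$,
\[
\prod_s(z_s+c)^l\cdot G(z+c)\in S_v[c].
\]
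The first factor is monic in $c$, with color-symmetric coefficients. Comparing coefficients from the top degree down gives $G(z+c)\in S_v[c]$. Hence $G\in S_v$.
\end{proof}

\end{document}
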